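\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\U{{\bf U}}
\def\ep{\epsilon}
\def\al{\alpha}
\def\ga{\gamma}
\def\om{\omega}
\def\sg{\sigma}
\def\A{{\cal A}}
\def\C{{\cal C}}
\def\E{{\cal E}}

\title{Gutzwiller's conjecture and ergodicity of the strongly\\
anisotropic Kepler problem via index comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bound trajectory of the planar anisotropic Kepler problem defines a binary
sequence, which records on which side of the origin it crosses the heavy axis.
Gutzwiller conjectured in the 1970s that this sequence determines the trajectory.
We prove the conjecture for every sufficiently large mass ratio, by showing that
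a global return map is topologically conjugate to the baker's map. For the same
mass ratios, every periodic solution is hyperbolic, almost every solution has a
positive Lyapunov exponent, and the flow is ergodic on each negative energy
level. The proof reduces the linearized flow to a scalar Sturm--Liouville
operator and bounds its oscillation from both sides. Along a periodic solution
this fixes the $\om$-Morse index for all $\om$ on the unit circle.
\end{abstract}

{\bf Keywords:} anisotropic Kepler problem, symbolic dynamics, hyperbolicity,
$\om$-Morse index, ergodicity.

{\bf AMS Subject Classification:} 70F05, 37D25, 37B10, 37J25

\section{Introduction and main results}

The planar anisotropic Kepler problem describes a particle in a Coulomb field
whose mass is $\mu>1$ in the $x$-direction and $1$ in the $y$-direction. Put
$\ep=1/\mu$. With position $q=(x,y)=r(\cos\al,\sin\al)$ and momentum $p=(a,b)$,
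the equations are
\begin{equation}\label{eq}
\dot x=\ep a,\qquad \dot y=b,\qquad \dot a=-\frac{x}{r^3},\qquad
\dot b=-\frac{y}{r^3}.
\end{equation}
All negative energy levels are equivalent by scaling, so we work on
\begin{equation}\label{en}
\frac12(\ep a^2+b^2)-\frac1r=-1 .
\end{equation}
The $x$-axis is called the {\it heavy axis}. A solution not contained in it
keeps crossing it unless a collision with the origin occurs. The signs
$s_j\in\{\pm1\}$ of $x$ at the successive crossings form the {\it itinerary} of
the solution.

Gutzwiller introduced (\ref{eq}) as the classical model of a donor electron in
a semiconductor, and it became a basic test case for his trace formula. On
numerical evidence he conjectured that trajectories and binary sequences
correspond one to one (\cite{Gu1}, 1973; \cite{Gu2}, 1977; see also Chapter 11
of \cite{Gu3}). His semiclassical quantization rests on this correspondence and
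on the instability of all periodic orbits. The earlier results closest to ours
are the following.

(i) The existence of trajectories with prescribed sequences was studied by
Gutzwiller \cite{Gu2} and Devaney \cite{De1}, who obtained symbolic dynamics in
the range $\mu>9/8$. See also Casasayas and Llibre \cite{CL}. These results do
not give uniqueness.

(ii) Some lower bound on $\mu$ is needed. Stable periodic orbits were found
numerically for weak anisotropy by Broucke (see \cite{Gu3}), and by Contopoulos
and Harsoula \cite{CH} up to $\mu\approx1.75$.

(iii) Hu and Yu \cite{HY} developed an index theory for the solutions of zero
energy. Hu, Ou, Qiao and Yang \cite{HOQY} recently studied relative periodic
orbits in problems of this type.

We know of no mass ratio for which uniqueness, hyperbolicity of all periodic
orbits, or ergodicity has been proved. We prove all three for $\mu\ge\mu_0$,
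where $\mu_0$ is an absolute constant which we do not compute. It is the same
constant in all the theorems below. We say that a sequence has a {\it constant
tail} if it is constant for all large $j$, or for all large $-j$.

\begin{theorem}\label{T1}
There is $\mu_0>1$ such that the following holds for all $\mu\ge\mu_0$. For
every sequence $(s_j)_{j\in\Z}$ of signs without a constant tail, there is
exactly one solution of (\ref{eq})--(\ref{en}) with $y(0)=0<\dot y(0)$ and
itinerary $(s_j)$, where $s_0$ is read at $t=0$. This solution is defined for
all $t\in\R$. Conversely, the itinerary of every solution defined on $\R$ is a
bi-infinite sequence without a constant tail.
\end{theorem}

A more precise statement includes the collision orbits. Call a point of
(\ref{en}) with $b=0$ and $y\ne0$ an {\it apex}. Let $\Sigma$ be the set of
apexes modulo the symmetry $(y,b)\mapsto(-y,-b)$. Let $\C\subset\Sigma$ be the
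set of those whose orbit collides before its next crossing, and let
$\Pi:\Sigma\setminus\C\to\Sigma$ be the map to the next apex. For $z\in\Sigma$
denote the future signs by $s_0,s_1,\dots$ and the past signs by
$s_{-1},s_{-2},\dots$. Define
\begin{equation}\label{code}
\Xi_+(z)=\sum_{j\ge0}2^{-j-1}s_j,\qquad \Xi_-(z)=\sum_{j\ge0}2^{-j-1}s_{-j-1},
\end{equation}
where a sum stops if the orbit meets a collision.

\begin{theorem}\label{T2}
For $\mu\ge\mu_0$, the map $(\Xi_+,\Xi_-):\Sigma\to(-1,1)^2$ is a homeomorphism.
It sends $\C$ onto $\{\Xi_+=0\}$ and conjugates $\Pi$ to the baker's map
$$(\Xi_+,\Xi_-)\mapsto\Big(2\Xi_+-s,\ \frac{\Xi_-+s}{2}\Big),\qquad
s={\rm sgn}\,\Xi_+ .$$
\end{theorem}

The linearized flow along a solution will be reduced to the operator
\begin{equation}\label{op}
\A=\A_0+(1-\ep)\sin^2\al,\qquad \A_0=-\frac{d}{dt}\,r^3\frac{d}{dt}-1 .
\end{equation}
Suppose the solution has period $T$, and let $\om$ belong to the unit circle
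$\U$. We write $\phi_\om(\A)$ and $\nu_\om(\A)$ for the Morse index and the
nullity of $\A$ under the boundary conditions $n(T)=\om n(0)$,
$\dot n(T)=\om\dot n(0)$.

\begin{theorem}\label{T3}
For $\mu\ge\mu_0$, every periodic solution of (\ref{eq})--(\ref{en}) is
hyperbolic on its energy level, with positive multipliers. If it crosses the
heavy axis $N$ times in a period, then $\phi_\om(\A)=N$ and $\nu_\om(\A)=0$ for
all $\om\in\U$.
\end{theorem}

\begin{theorem}\label{T4}
For $\mu\ge\mu_0$, the flow of (\ref{eq}) on (\ref{en}) is ergodic with respect
to the Liouville measure, and has a positive Lyapunov exponent almost everywhere.
\end{theorem}

These theorems are all derived from one property of $\Pi$. Throughout the paper
we put
\begin{equation}\label{var}
v=\ep a,\qquad h=1+\frac{\ep a^2}{2},\qquad u=hx,\qquad
\xi=\frac{h^{\ga}u}{\sqrt{1-u^2}},\qquad \ga=\frac18 .
\end{equation}
At an apex $r=1/h$ and $u=\cos\al$, so $(\xi,a)$ identifies $\Sigma$ with $\R^2$.

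\begin{theorem}\label{T5}
For $\mu\ge\mu_0$, all four entries of $D\Pi$ in the coordinates $(\xi,a)$ are
positive at every point of $\Sigma\setminus\C$.
\end{theorem}

The $\om$-index viewpoint of Theorem \ref{T3} comes from Hu, Long and Sun
\cite{HLS}, and the splitting (\ref{op}) resembles theirs for the elliptic
Lagrangian solutions. They write the linearized operator as a reference operator
plus a parameter times a potential, control its $\om$-index by monotonicity, and
obtain hyperbolicity from non-degeneracy for all $\om\in\U$. Here the solutions
are not known explicitly. However, the reference operator in (\ref{op})
annihilates the momentum $b$ along every solution, and $\A\ge\A_0$. This bounds
the oscillation of $\A$ from above, for all $\mu>1$. For large $\mu$ we prove a
matching lower bound between any two consecutive apexes, with the boundary
condition $d\xi=0$. The two bounds together give Theorem \ref{T5}. Since they
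hold arc by arc, they also apply to non-periodic solutions.

Several other ideas are borrowed. Working in momentum space goes back to Moser
\cite{Mo} and, for this problem, to Gutzwiller, who also used the variable $u$.
The blow-up of the collision is that of McGehee \cite{Mc} and Devaney
\cite{De1}. Devaney \cite{De2} conjugated a map of H\'enon to the baker's map by
means of invariant sectors. The passage from positive matrices to Lyapunov
exponents is due to Wojtkowski \cite{Wo}. Ergodicity is obtained by Hopf's
argument within Pesin theory.

Section 2 sets up the return map and the linearized equations, and \S3 gives the
upper bound. The lower bound is proved by averaging in \S4 when $u$ stays away
from $0$, and by a Riccati equation in \S5 when $u\to0$. Theorems \ref{T5} and
\ref{T3} are proved in \S6, Theorems \ref{T2} and \ref{T1} in \S7, and Theorem
\ref{T4} in \S8. Some remaining questions are listed in \S9.

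\section{Preliminaries}

\subsection{The return map}

By (\ref{en}) we have $r\le1$, $b^2r=2(1-hr)$ and $v^2\le2\ep h\le2\ep/r$. Since
$\ddot y=-y/r^3$, a maximal time interval on which $y\ne0$ has length at most
$\pi$, and $|y|$ is strictly concave on it. It therefore contains exactly one
apex, and each of its ends is a transverse crossing or a collision. Hence
$\Sigma\setminus\C=D_+\cup D_-$, where $D_\pm=\{s_0=\pm1\}$ are open, and $\Pi$
is an analytic embedding. It preserves the area $dx\,da=h^{-1}du\,da$, whose
total mass is finite. The word {\it area} will always refer to this measure.

The map $z\mapsto-z$ commutes with $\Pi$ and exchanges $D_+$ and $D_-$. Time
reversal acts by $\iota(\xi,a)=(\xi,-a)$. We have $\Pi^{-1}=\iota\Pi\iota$ and
$\Xi_-=\Xi_+\circ\iota$.

An {\it arc} is a piece of solution joining two consecutive apexes. We
parametrize it by $[t_-,t_+]$, with the crossing at $t=0$, and by symmetry we
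take $b>0$ on $(t_-,t_+)$. The subscripts $-,0,+$ denote values at $t_-,0,t_+$.
We shall often use
\begin{equation}\label{L}
L=xb-yv=r^2\dot\al,\qquad \dot L=-(1-\ep)\frac{xy}{r^3},\qquad L^2\le2r .
\end{equation}

\begin{lemma}\label{quad}
Let $Q=\{\xi\ge0,\ a\ge0\}$. Then $Q\setminus\{0\}\subset D_+$. Consequently
$\C\cap\iota\C=\{0\}$.
\end{lemma}

\begin{proof}
Start from such an apex with $y>0$. Initially $L\le0$, and $x>0$ immediately
afterwards. While $x,y>0$, the function $L$ decreases strictly, so
$\frac{d}{dt}(x/y)=-L/y^2>0$. Thus $x$ remains positive as long as $y$ does, and
$L^2\le2r$ excludes a collision. The second claim follows by symmetry, because
the origin is the apex of a free fall along the $y$-axis.
\end{proof}

\subsection{A volume preserving compactification}

Put $e=(\cos\al,\sin\al)$, $e^\perp=(-\sin\al,\cos\al)$ and
$M={\rm diag}(\ep,1)$. In the variables $\rho=\sqrt r$, $\hat p=\rho p$ and the
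time $d\tau=\rho^{-3}dt$, the system becomes
\begin{equation}\label{mc}
\frac{d\rho}{d\tau}=\frac{\rho}{2}\,e\cdot M\hat p,\qquad
\frac{d\hat p}{d\tau}=\frac12(e\cdot M\hat p)\hat p-e,\qquad
\frac{d\al}{d\tau}=e^\perp\cdot M\hat p .
\end{equation}
Allowing both signs of $\rho$, this is an analytic flow on the closed manifold
$\{\rho^2+\frac12\hat p\cdot M\hat p=1\}\times S^1$. The Liouville measure of
(\ref{en}) is $r^3dp\,d\al$, so (\ref{mc}) preserves $|\rho|^3dp\,d\al$. After
the ellipsoid is mapped linearly to a round sphere, $p=\hat p/\rho$ is a central
projection, and $|\rho|^3dp$ is a constant multiple of the spherical measure.
Thus (\ref{mc}) preserves a smooth positive volume.

A collision orbit tends to $\{\rho=0\}$ and is not recurrent. By Poincar\'e's
recurrence theorem, the points of $\Sigma$ whose orbit collides in the future or
in the past form a set of zero area.

\subsection{The scalar linearized equation}

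Use $(p,\al)$ as coordinates on (\ref{en}). For a variation
$(\delta p,\delta\al)$ within this level define
\begin{equation}\label{nm}
n=-e^\perp\cdot\delta p,\qquad m=r(\delta\al+L\,e\cdot\delta p).
\end{equation}
These are coordinates on the tangent space modulo the direction of the flow.

\begin{lemma}\label{jac}
Let $\kappa=\cos^2\al+\ep\sin^2\al$. Under the linearized flow,
\begin{equation}\label{J}
\dot n=m/r^3,\qquad \dot m=-\kappa n .
\end{equation}
Equivalently, $\A n=0$.
\end{lemma}

\begin{proof}
Since $n$ and $m$ vanish on the direction of the flow, we may change time. With
$'=r^2d/dt$ the system reads $p'=-e$, $\al'=L$, where $L=r\,e^\perp\cdot Mp$ and
$1/r=1+\frac12p\cdot Mp$. Write $\delta p=-ne^\perp+\beta e$. The equation
$\delta p'=-e^\perp\delta\al$ gives $n'=\delta\al+L\beta=m/r$ and $\beta'=-Ln$.
Using $L'=-e\cdot\nabla_pL+L\,\partial_\al L$, we get
$$(m/r)'=\delta L+L'\beta-L^2n
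=-(e^\perp\cdot\nabla_pL+L^2)\,n+(\partial_\al L)\,m/r .$$
Here $e^\perp\cdot\nabla_pL=r\kappa-L^2$ and
$\partial_\al L=-r\,e\cdot Mp=-r'/r$. Hence $m'=-r^2\kappa n$.
\end{proof}

\subsection{A change of frame}

Along an arc, the inequality $v^2r\le2\ep$ gives
\begin{equation}\label{Delta}
\Delta:=y\sin\al+xbL=\frac{y^2}{r}+x^2b^2-xybv
\ge\Big(1-\sqrt{\ep/2}\Big)\Big(\frac{y^2}{r}+x^2b^2\Big)>0 .
\end{equation}
We may therefore write
\begin{equation}\label{frame}
(n,m)=A\,(\sin\al,\,xL)+\frac{W}{\Delta}\,(b,-y),\qquad
A=\frac{yn+bm}{\Delta},\quad W=xLn-m\sin\al .
\end{equation}
Put $f=vL+\ep\sin\al$. By (\ref{L}) we have $\frac{d}{dt}\sin\al=xL/r^3$ and
$\frac{d}{dt}(xL)=f-\kappa\sin\al$. Then (\ref{J}) yields
$$\dot W=fn,\qquad \frac{d}{dt}(A\Delta)=(1-\kappa)bn,\qquad
\dot\Delta=(1-\kappa)b\sin\al+bf .$$
Thus (\ref{J}) is equivalent to the trace-free system
\begin{equation}\label{AW}
\dot A=-\sg A+KW,\qquad \dot W=(f\sin\al)A+\sg W,\qquad
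\sg=\frac{bf}{\Delta},\quad K=\frac{(1-\ep)b^2\sin^2\al}{\Delta^2}.
\end{equation}
Since $\frac{d}{dt}(vxr)=-\ep\cos^2\al+v^2r(1+\cos^2\al)+vxb\sin\al$, the
Riccati equation for $\zeta=W/A$ takes the form
\begin{equation}\label{ric}
\frac{d}{dt}(\zeta-vxr)=\ep-2v^2r+2\sg\zeta-K\zeta^2 .
\end{equation}
For a vector tangent to the section $b=0$, with either sign of $y$, formula
(\ref{nm}) gives $n=\sin\al\,da$ and $m=r\,d\al+xL\,da$. Hence at an apex
\begin{equation}\label{AB}
A=da,\qquad W=r\,du,\qquad
B:=W+\ga\,vxr\sin^2\al\;A=r|\sin\al|^3h^{-\ga}\,d\xi .
\end{equation}

\section{Comparison with the reference operator}

The following proposition holds for every $\mu>1$.

\begin{proposition}\label{upper}
A nonzero real solution of $\A n=0$ has at most one zero on a closed arc
$[t_-,t_+]$. Moreover $\partial a_+/\partial\xi_->0$ on $\Sigma\setminus\C$.
\end{proposition}

\begin{proof}
From $r^3\dot b=-y$ we get $\A_0b=0$. The potential $\A-\A_0=(1-\ep)\sin^2\al$
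is positive on the arc except at $t=0$. By Sturm's comparison theorem, $b$ would
vanish strictly between two zeros of $n$, whereas $b>0$ on $(t_-,t_+)$.

Now take an initial vector with $da_-=0$ and $d\xi_->0$. At $t_-$ we have $A=0$,
$W>0$ and $y<0$, so $n=0$ and $m>0$ by (\ref{frame}). Therefore $n>0$ on
$(t_-,t_+]$. At $t_+$ we have $n=\sin\al\,da_+$ with $\sin\al>0$.
\end{proof}

\section{Arcs on which $u$ stays away from zero}

Define $\ell$ and $w$ by $\sinh\ell=a\sqrt{\ep/2}$ and $w=\tanh\ell$, so that
$h=\cosh^2\ell$. The next lemma is uniform up to the boundaries $u=1$ and
$w=\pm1$.

\begin{lemma}\label{avg}
Fix $\delta\in(0,1)$. For small $\ep$, every apex with $u\ge\delta$ lies in
$D_+$. Along its arc $u\ge\delta/2$, and $u$, $\ell$, $\log\xi$ vary by
$O(\sqrt\ep)$. In terms of the initial values $(u,w)$,
\begin{equation}\label{map}
\log\xi_+=\log\xi_-+\sqrt{2\ep}\,\big(wG(u)+\sqrt\ep\,E_1\big),\qquad
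\ell_+=\ell_-+\sqrt\ep\,E_2 ,
\end{equation}
where $E_1,E_2$ are bounded in $C^1([\delta,1]\times[-1,1])$ uniformly in $\ep$.
The function $G$ is independent of $\ep$, and $G>0$, $dG/du<0$ on $(0,1]$.
\end{lemma}

\begin{proof}
Put $Y=hy$, $P=b/\sqrt h$ and $R=hr$. Then $R^2=u^2+Y^2$ and $P^2=2/R-2$. With
the time $d\lambda=h^{3/2}dt$ and $'=d/d\lambda$, the equations are
\begin{equation}\label{slow}
\begin{aligned}
u'&=\sqrt{2\ep}\,w\,(1-u^2R^{-3}),&\qquad \ell'&=-\tfrac12\sqrt{2\ep}\,uR^{-3},\\
Y'&=P+2w\ell'Y,& P'&=-YR^{-3}-w\ell'P ,
\end{aligned}
\end{equation}
and $w'=(1-w^2)\ell'$. For fixed $u$, the curve of admissible $(Y,P)$ is
parametrized by
$$Y=\sqrt{1-u^2}\,\sin\psi,\quad P=\sqrt{1-u^2}\,F(R)\cos\psi,\quad
R^2=\sin^2\psi+u^2\cos^2\psi,\quad F(R)=\sqrt{\frac{2}{R+R^2}} .$$
The polar angle $\theta$ of $(P,Y)$ satisfies
$$\theta'=\cos^2\theta+R^{-3}\sin^2\theta+3w\ell'\sin\theta\cos\theta .$$
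It is the argument of $(F\cos\psi,\sin\psi)$, so it is analytic in $(u,\psi)$ up
to $u=1$. For $\ep=0$ we have $\psi'=F$ and $\theta'\ge1$, which shows
$\partial\theta/\partial\psi\ge1/F>0$. Hence $R$ is analytic in $(u,\theta)$ for
$0<u\le1$. As $R=1$ at $u=1$, the quotient $(1-u^2R^{-3})/(1-u^2)$ is analytic
there too.

For $u\ge\delta/2$ and small $\ep$ we can take $\theta\in[-\pi/2,\pi/2]$ as the
time along the arc. The $\theta$-derivatives of $u,w,\ell,\log\xi$ are then
$\sqrt\ep$ times analytic functions of $(u,w,\theta,\sqrt\ep)$ on a compact set,
and the boundaries $u=1$, $w=\pm1$ are invariant. Smooth dependence on initial
values and parameters gives the stated bounds and (\ref{map}), with
$$G=\frac{1}{u(1-u^2)}\int(1-u^2R^{-3})\,d\lambda-\ga\int uR^{-3}d\lambda .$$
Here the integrals are taken from apex to apex for $\ep=0$.

To evaluate them, let
$$j(u)=\int P\,dY=(1-u^2)g(u),\qquad
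g(u)=\int_{-\pi/2}^{\pi/2}F(R)\cos^2\psi\,d\psi .$$
Differentiation gives $j_u=-\int uR^{-3}d\lambda$. Integration by parts gives
$$j=\int P^2d\lambda=\int Y^2R^{-3}d\lambda
=\int\Big(\frac{P^2}{2}+1-u^2R^{-3}\Big)d\lambda ,$$
so the first integral in $G$ equals $j/2$. Thus $G=g/(2u)+\ga j_u$.

We have $0\le uR_u\le R$, $R_{uu}\ge0$, $-F\le RF_R\le0$ and $R^2F_{RR}\le2F$.
Hence $-g\le ug_u\le0$ and $u^2g_{uu}\le2g$. It follows that
$$j_u=-2ug+(1-u^2)g_u\ge-\frac{2g}{u},\qquad
j_{uu}=-2g-4ug_u+(1-u^2)g_{uu}\le\frac{2g}{u^2}.$$
With $\ga=1/8$ we obtain $G\ge g/(4u)>0$ and $G_u\le-g/(4u^2)<0$.
\end{proof}

\begin{proposition}\label{reg}
Fix $\delta\in(0,1)$. For small $\ep$, all entries of $D\Pi$ are positive on
$\{|u|\ge\delta\}$.
\end{proposition}

\begin{proof}
By symmetry let $u\ge\delta$. In the coordinates $(\log\xi,\ell)$ the two
partial derivatives are
$$u(1-u^2)\partial_u\qquad{\rm and}\qquad
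(1-w^2)\partial_w-2\ga wu(1-u^2)\partial_u .$$
By (\ref{map}) the diagonal entries are $1+O(\sqrt\ep)$. One off-diagonal entry
is positive by Proposition \ref{upper}. The other satisfies
$$\frac{1}{\sqrt{2\ep}}\frac{\partial\log\xi_+}{\partial\ell_-}
=(1-w^2)G-2\ga w^2u(1-u^2)G_u+O\big(\sqrt\ep\,(2-w^2-u^2)\big).$$
The main term is at least a positive constant times
$(1-w^2)+w^2(1-u^2)=1-u^2w^2$, and $1-u^2w^2\ge\frac12(2-w^2-u^2)>0$. So it
dominates the error.
\end{proof}

\section{The limiting case $u\to0$}

In this case the arc may pass arbitrarily close to the origin, and Lemma
\ref{avg} does not apply. We treat the two halves of the arc separately, because
their sizes can be very different.

The symmetry $(x,y,a,b)(t)\mapsto(x,-y,-a,b)(-t)$ turns a first half into a
second half. So consider a half arc $[0,T]$ from a crossing to an apex. We
{\it normalize} it by the scaling $(q,p,t)\mapsto(cq,c^{-1/2}p,c^{3/2}t)$ so
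that $r(T)=1$. The energy becomes $-k$ with $0<k\le1$, and accordingly
$h=k+\ep a^2/2$. The quantities $u$ and $hr$ are scale invariant, and
(\ref{ric}) is preserved if $\zeta$ is multiplied by $c^{3/2}$. After
normalization,
$$h(T)=1,\qquad x_T:=x(T)=u(T),\qquad v_T:=v(T)\in[-\sqrt{2\ep},\sqrt{2\ep}\,].$$
Put $d=|x_0|$. Below, $c$ and $C$ denote positive constants independent of $\ep$
and of the arc.

\subsection{Estimates on a half arc}

\begin{lemma}\label{half}
If $\ep$ and $|x_T|$ are small enough, then on a normalized half arc we have
$c\le T\le C$, $b^2\ge1/r$ for $y\le1/4$, and
\begin{equation}\label{est}
c(d+y)\le r\le C(d+y),\qquad |x-x_0|\le C\sqrt\ep\,y,\qquad
|a-a(T)|\le Cr^{-1/2}.
\end{equation}
Moreover
\begin{equation}\label{est2}
x_T-x_0=v_TT+O(\ep),\qquad \int_0^Tv^2r\,dt=\frac34v_T^2T+o(\ep),
\end{equation}
where $o(\ep)$ refers to the limit $\ep\to0$, $x_T\to0$.
\end{lemma}

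\begin{proof}
Follow the solution backwards from $T$. In the variables $(x,y,\sqrt\ep\,a,b)$
the equations depend smoothly on $\sqrt\ep$. For $\ep=0=x_T$ the solution has
$x\equiv0$ and $h\equiv1$, and $y$ is the Keplerian fall from rest at $y=1$.
Thus the part $y\ge1/4$ takes a time bounded above and below. On it $|\dot a|\le C$
and $|v|\le C\sqrt\ep$. At $y=1/4$, both $r$ and $hr$ are close to $1/4$.

Continue backwards as long as $hr\le1/2$. Then $b^2\ge1/r$ and $v^2\le\ep/r$, so
$|dx/dy|\le\sqrt\ep$. Hence $r\le1/3$, and $r(\tilde y)\ge c\,(r(y)+\tilde y-y)$
for $y\le\tilde y\le1/4$. This gives
$$|a-a(T)|\le C+\int_y^{1/4}r(\tilde y)^{-3/2}d\tilde y\le Cr^{-1/2}.$$
As a function of $a$, $\sqrt h$ has Lipschitz constant $\sqrt{\ep/2}$. Therefore
\begin{equation}\label{hr}
|\sqrt{hr}-\sqrt r|\le C\sqrt\ep .
\end{equation}
For small $\ep$ this keeps $hr$ strictly below $1/2$. So these bounds persist
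down to $y=0$, and (\ref{est}) follows.

For $y\le1/4$, $dt$ is comparable to $r^{1/2}dy$. Hence for each fixed $\beta$,
\begin{equation}\label{int}
\int_0^tr^\beta dt\le Cr(t)^{\beta+3/2}\quad(\beta>-3/2),\qquad
\int_0^Tr^\beta dt\le Cd^{\beta+3/2}\quad(\beta<-3/2).
\end{equation}
Since $v=v_T+O(\ep r^{-1/2})$, we get the first formula in (\ref{est2}) and
$\int v^2r\,dt=v_T^2\int r\,dt+O(\ep^{3/2})$. The time spent in $y\le y_1$ is
$O(y_1)$ for small $y_1$, and on $y\ge y_1$ the solution converges to the
Keplerian fall. For that fall, $y=(1-\cos E)/2$ and $dt$ is proportional to
$(1-\cos E)\,dE$, $0\le E\le\pi$. So the time average of $r$ tends to $3/4$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{sing}
There is $\delta>0$ such that, for small $\ep$, all entries of $D\Pi$ are
positive for every arc with $|u_-|\le\delta$ and $|u_+|\le\delta$.
\end{proposition}

\begin{proof}
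Suppose not. Then there is a sequence of arcs violating the conclusion, with
$\ep\to0$ and $u_\pm\to0$. We shall construct on these arcs a solution of
(\ref{AW}) such that
\begin{equation}\label{goal}
A>0\ \hbox{ on }[t_-,t_+],\qquad B(t_-)<0<B(t_+),
\end{equation}
and then deduce the conclusion from it. Regard $h$ as a function of $v$ and put
$$\Psi(x,v)=\big(1+\ga-\ga h^2x^2\big)\frac{vx}{h}.$$
This function scales like $\zeta$. By (\ref{AB}), at an apex we have
$B/A=\zeta-vxr+\Psi$.

{\it Step 1. The value at the crossing.} Passing to a subsequence, we are in one
of two cases: (I) $|u_0|/\ep$ is bounded, or (II) $|u_0|/\ep\to\infty$. By
(\ref{hr}) at $t=0$, in the normalization of either half these mean respectively
that $d/\ep$ is bounded, or that $d/\ep\to\infty$. In both cases $d\to0$. In
case (I) the constants below may depend on the bound for $d/\ep$. Let $\zeta$
solve (\ref{ric}) with $(\zeta-vxr)(0)=\zeta_*$, where
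$$\zeta_*=0\ \hbox{ in case (I)},\qquad
\zeta_*=-\Psi(x_0,v_0)\ \hbox{ in case (II)}.$$
The symmetry exchanging the two halves changes the signs of $\zeta$, $vxr$ and
$\Psi$, and so respects this choice. It is thus enough to show, on a normalized
second half, that $\zeta$ stays finite and that $\zeta-vxr+\Psi>0$ at $T$.

We claim that
\begin{equation}\label{match}
\zeta_*+\Psi(x_0,v_T)=o(\ep).
\end{equation}
In case (I) the left side is $O(\sqrt\ep\,d)=O(\ep^{3/2})$. In case (II),
(\ref{est}) gives $|v_0-v_T|\le C\ep d^{-1/2}=o(\sqrt\ep)$. So $h\to1$ uniformly
for $v$ between $v_0$ and $v_T$. Since $0\le v\,\partial_vh\le2h$, we have
$|\partial_v\Psi(x_0,v)|\le Cd$ there. The left side of (\ref{match}) is then
$O(\ep\sqrt d)$.

{\it Step 2. The error term.} Write (\ref{ric}) as
\begin{equation}\label{ie}
\zeta(t)=\zeta_*+vxr+\int_0^t(\ep-2v^2r)\,dt+\E(t),\qquad
\E(t)=\int_0^t(2\sg\zeta-K\zeta^2)\,dt .
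\end{equation}
Lemma \ref{half} and (\ref{Delta}) give $\Delta\ge cr$ and
$|v|\le C(\sqrt\ep+\ep r^{-1/2})$. Together with $b^2\le2/r$ and $L^2\le2r$,
they give
$$K\le Cr^{-3},\qquad |\sg|\le C(\sqrt\ep\,r^{-1}+\ep r^{-3/2}),\qquad
|vxr|\le C(\sqrt\ep\,d\,r+\ep r^{3/2}).$$
Put $\eta=0$ in case (I) and $\eta=\sqrt\ep\,d$ in case (II). The sum of the
first three terms on the right of (\ref{ie}) is bounded in absolute value by
$C_1(\eta+\ep r^{3/2})$ for some constant $C_1$. In case (I) this uses
$d\le C\sqrt{\ep r}$.

As long as $|\zeta|\le2C_1(\eta+\ep r^{3/2})$, the bounds (\ref{int}) and
$r^{-3/2}\le Cr^{-2}$ yield
$$|\E(t)|\le C\Big(\eta\sqrt\ep+\eta\ep d^{-1/2}+\eta^2d^{-3/2}
+\ep^{3/2}r^{3/2}\Big)\le C\Big(\eta\sqrt{\ep/d}+\ep^{3/2}r^{3/2}\Big).$$
In both cases this is $o(1)\,(\eta+\ep r^{3/2})$, uniformly in $t$. By
continuation, $\zeta$ exists and satisfies the assumed bound on all of $[0,T]$.
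Furthermore $|\E(T)|\le C(\ep\sqrt d+\ep^{3/2})=o(\ep)$.

{\it Step 3. The sign at the apex.} By (\ref{est2}),
$$\Psi(x_T,v_T)-\Psi(x_0,v_T)=(1+\ga+o(1))\,v_T(x_T-x_0)=(1+\ga)v_T^2T+o(\ep).$$
Combining this with (\ref{est2}), (\ref{match}), (\ref{ie}) and $v_T^2\le2\ep$,
we obtain
\begin{equation}\label{gain}
(\zeta-vxr+\Psi)(T)=T\Big(\ep-\big(\tfrac12-\ga\big)v_T^2\Big)+o(\ep)
\ge2\ga T\ep+o(\ep)>0
\end{equation}
far enough along the sequence. Solving $\dot A=(K\zeta-\sg)A$ with $A(0)=1$ and
putting $W=\zeta A$ gives (\ref{goal}).

{\it Step 4. Positivity.} Call this solution $(A_1,W_1)$. Let $(A_2,W_2)$ be the
solution with $A_2=0$ and $B_2=1$ at $t_-$. By Proposition \ref{upper},
$A_2(t_+)>0$. The Wronskian $A_1W_2-A_2W_1$ is a positive constant, and at $t_+$
it equals $A_1B_2-A_2B_1$. Hence $B_2(t_+)>0$. By (\ref{goal}), the solution
with $A=1$ and $B=0$ at $t_-$ is a combination of these two with positive
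coefficients. So it also has $A>0$ and $B>0$ at $t_+$. By (\ref{AB}) all entries
of $D\Pi$ are positive, a contradiction.
\end{proof}

\section{Hyperbolicity and the $\om$-index}

Fix $\delta$ as in Proposition \ref{sing}, small enough for Lemma \ref{half} to
apply. Call an arc {\it steep} if $|u_\pm|\le\delta$. For small $\ep$, every
other arc has $|u_-|\ge\delta/2$, by Lemma \ref{avg} and the symmetries.

\begin{proof}[Proof of Theorem \ref{T5}]
Apply Proposition \ref{sing} to the steep arcs, and Proposition \ref{reg} with
$\delta/2$ to the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The Poincar\'e map of the solution is $\Pi^N$. Its derivative at the fixed point
has positive entries and determinant $1$. So the product of the diagonal entries
exceeds $1$, and the trace exceeds $2$. This proves hyperbolicity with positive
multipliers. By Lemma \ref{jac}, $\nu_\om(\A)=0$ for all $\om\in\U$.

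The expanding eigenvector can be chosen with positive components. The
corresponding Floquet solution has $n=\sin\al\,da$ with $da>0$ at every apex. It
therefore changes sign on each arc, and by Proposition \ref{upper} it has exactly
$N$ zeros in a period. By the oscillation theory of periodic Sturm--Liouville
operators \cite{Ea}, $0$ lies in a spectral gap with exactly $N$ bands below it.
Each band contributes one eigenvalue to each $\om$ boundary problem, so
$\phi_\om(\A)=N$.
\end{proof}

\section{Study of the binary coding}

We first describe $\Pi$ near $\C$ and near infinity. The constant $\mu_0$ is
chosen so that Theorem \ref{T5} and the next lemma hold for $\mu\ge\mu_0$.

\begin{lemma}\label{ends}
For small $\ep$ the following hold.

(i) $a_+<a_-$ on $D_+$.

(ii) If $z\in D_+$ tends to a point of $\C$, then $a_+\to-\infty$, and
eventually $\xi_+<0$.

(iii) If $\xi_-\ge0$ and $a_-\ge\sqrt{2/\ep}$, then $\xi_+>0$ and $a_+\ge a_-/2$.
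\end{lemma}

\begin{proof}
(i) On a non-steep arc starting in $D_+$ we have $x>0$, so $a$ decreases. On a
normalized half of a steep arc, (\ref{est}), (\ref{int}) and $b^2\le2/r$ give
$$\int_0^T\frac{x}{r^3}\,dt\ge\int_0^T\frac{d-C\sqrt\ep\,r}{r^3}\,dt
\ge(c-C\sqrt\ep)\,d^{-1/2}.$$
This inequality and the last one in (\ref{est}) are scale invariant. Hence on a
whole steep arc with $x_0>0$, in any scale,
\begin{equation}\label{kick}
a_--a_+\ge c\,x_0^{-1/2},\qquad |a-a_-|\le Cx_0^{-1/2}.
\end{equation}

(ii) The arcs come arbitrarily close to the origin while $h_-$ stays bounded. By
Lemma \ref{avg} and $r\ge|u|/h$, they are eventually steep. Since $r\ge cx_0$,
we have $x_0\to0$, so $a_+\to-\infty$ by (\ref{kick}). Now normalize the second
half. Then $v_T\to-\sqrt{2\ep}$. By (\ref{kick}),
$\sqrt d=\sqrt{h_+x_0}\le\sqrt{h_-x_0}+C\sqrt\ep$, and the scale invariant
quantity $h_-x_0$ tends to $0$. So eventually $d\le C\ep$, and (\ref{est2})
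gives $x_T<0$.

(iii) The apex is in $D_+$ by Lemma \ref{quad}. It suffices to show $a\ge a_-/2$
along the arc, since then $x$ increases. On a non-steep arc this holds because
$\sinh\ell_-\ge1$ and $\ell$ varies by $O(\sqrt\ep)$. On a steep arc normalize
the first half. Then $v_-\ge\sqrt\ep$, that is, $a_-\ge\ep^{-1/2}$. By
(\ref{est2}) we have $x_0=x_-+v_-T+O(\ep)\ge c\sqrt\ep$. So
$|a-a_-|\le C\ep^{-1/4}$ by (\ref{kick}).
\end{proof}

Write $z\le\tilde z$ if $\tilde z-z\in Q$, and $z\ll\tilde z$ if both coordinates
of $\tilde z-z$ are positive. Let $[z,\tilde z]$ be the rectangle of points
between $z$ and $\tilde z$ in this order.

\begin{lemma}\label{order}
(i) Let $z\le\tilde z$ and $z\ne\tilde z$. If $z\in D_+$ then $\tilde z\in D_+$,
and if $\tilde z\in D_-$ then $z\in D_-$. In both cases $\Pi z\ll\Pi\tilde z$.

(ii) No itinerary has an infinite constant tail.

(iii) $\Xi_+(z)\to\pm1$ as $z\to\infty$ within $\pm Q$.
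\end{lemma}

\begin{proof}
(i) Let $z\in D_+$ and move along the segment to $\tilde z$. While we remain in
$D_+$, both coordinates of the image increase strictly by Theorem \ref{T5}. So
$\C$ is never reached, by Lemma \ref{ends}(ii). The other case is symmetric.

(ii) By symmetry, suppose that some point $z$ has $s_j=+1$ for all $j\ge0$. By
(i), so does every point of $z+Q$. By Lemma \ref{ends}(i), none of these points
is recurrent. This contradicts Poincar\'e's recurrence theorem, since the total
area is finite.

(iii) Fix $N$. For large $a$, the first $N$ signs of $(0,a)$ are $+1$, by Lemmas
\ref{quad} and \ref{ends}(iii). The same holds for $(\xi,0)$ with $\xi$ large.
Indeed, by Lemma \ref{avg}, $\ell$ and $\log\xi$ change by a bounded amount in
each step, so $u$ remains close to $1$ for $N$ steps. Every sufficiently distant
point of $Q$ lies above one of these two points, and (i) applies.
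\end{proof}

\begin{proposition}\label{sep}
If $z\ll\tilde z$, then the future itineraries of $z$ and $\tilde z$, finite or
infinite, are different.
\end{proposition}

\begin{proof}
Suppose they agree. By Lemma \ref{order}(i) and induction, all points of
$[z,\tilde z]$ have this same itinerary. It is infinite, because collision orbits
have zero area.

Take $z_1\ll z_2$ in this rectangle. The compact set $\Pi[z_1,z_2]$ is contained
in $[\Pi z_1,\Pi z_2]$, and it misses two of the corners by Lemma
\ref{order}(i). Since $\Pi$ preserves area, the area of $[\Pi^jz_1,\Pi^jz_2]$ is
strictly increasing in $j$. Hence $(z_1,z_2)$ is not recurrent under
$\Pi\times\Pi$. These pairs form a set of positive measure in
$\Sigma\times\Sigma$, which again contradicts the recurrence theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Under (\ref{code}), the finite words correspond bijectively to the dyadic
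rationals of $(-1,1)$. The infinite words without a constant tail correspond
bijectively to the other points of $(-1,1)$. By Lemma \ref{order}(ii), the
functions $\Xi_\pm$ take values in $(-1,1)$ and determine the itinerary. The
description of $\C$ and the conjugacy formula follow from (\ref{code}).

{\it Continuity.} At a point with infinite future itinerary, any finite number of
signs is locally constant. If $z\in D_+$ tends to a point of $\C$, then
$\Pi z\to\infty$ within $-Q$ by Lemma \ref{ends}(ii). So
$\Xi_+(z)=\frac12(1+\Xi_+(\Pi z))\to0$ by Lemma \ref{order}(iii). The same holds
from $D_-$. Thus $\Xi_+$ is continuous at the points of $\C$, and hence at their
preimages. So is $\Xi_-=\Xi_+\circ\iota$.

{\it Injectivity.} Let $z\ne\tilde z$ have the same itinerary. By Proposition
\ref{sep}, applied to these points and to their images under $\iota$, they share
a coordinate. In particular they are ordered. If they were not in $\C$, their
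images would contradict Proposition \ref{sep}, by Lemma \ref{order}(i). So both
lie in $\C$, and likewise in $\iota\C$. This contradicts Lemma \ref{quad}.

{\it Surjectivity.} The quadrants $\pm Q$ and $\pm\iota Q$ cover $\Sigma$. By
Lemma \ref{order}(iii), $\max(|\Xi_+|,|\Xi_-|)\to1$ at infinity. So the map into
$(-1,1)^2$ is proper, and its image is closed. By invariance of domain the map is
open. It is therefore a homeomorphism onto the square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Every crossing with $\dot y>0$ lies on exactly one arc, so these crossings
correspond bijectively to the points of $\Sigma\setminus\C$. Existence and
uniqueness now follow from Theorem \ref{T2}. The solutions on the heavy axis
collide, so the converse follows from \S2.1 and Lemma \ref{order}(ii).

It remains to exclude infinitely many crossings in finite time, say in the future.
In that case $r\to0$ and $q\cdot p\to0$. Since
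$\frac{d}{dt}(q\cdot p)=1/r-2$, eventually $q\cdot p<0$. So the apexes $z_j$
satisfy $xa<0$ for large $j$, and $h=1/r\to\infty$. Thus $\iota z_j\to\infty$
within $Q\cup(-Q)$. By Lemma \ref{order}(iii), $s_{j-1}=s_{j-2}$ for all large
$j$. This contradicts Lemma \ref{order}(ii).
\end{proof}

\section{Study of the Liouville measure}

We work with the smooth volume preserving flow (\ref{mc}) on the invariant set
$\rho>0$. The time change $dt=\rho^3d\tau$ preserves ergodicity and, since
$\rho\le1$, the positivity of a Lyapunov exponent.

\begin{lemma}\label{lyap}
For almost every $z\in\Sigma$, every nonzero tangent vector with
$d\xi\,da\ge0$ has a positive forward Lyapunov exponent.
\end{lemma}

\begin{proof}
In the coordinates $(A,B)$ of (\ref{AB}), the matrix $(\pi_{ij})$ of $D\Pi$ has
positive entries and determinant $1$. After one step the vector has $AB>0$. Each
further step multiplies $AB$ by at least
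$\pi_{11}\pi_{22}+\pi_{12}\pi_{21}=1+2\pi_{12}\pi_{21}>1$. On a compact set
$S\subset\Sigma\setminus\C$ this factor is bounded away from $1$, and
$\sqrt{AB}$ is bounded by a constant times the norm modulo the flow direction.
By Birkhoff's theorem applied to a flow box, almost every point of $S$ returns to
$S$ with positive frequency in the time $\tau$. This gives exponential growth.
Finally exhaust $\Sigma\setminus\C$ by compact sets.
\end{proof}

The three exponents of (\ref{mc}) are thus positive, zero and negative almost
everywhere. We use Pesin's stable manifold and absolute continuity theorems for
smooth volume preserving flows on closed manifolds (\cite{Pe}, \cite{PS},
\cite{BP}). After projection to $\Sigma$ along the flow, they give the following
statements and their analogues for unstable curves.

\begin{itemize}
\item[(P1)] Almost every $z$ lies in an open $C^1$ arc
$W^s_{loc}(z)\subset\Sigma$, depending measurably on $z$ and tangent at $z$ to
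the contracting direction. The orbits of its points are forward asymptotic to
that of $z$, up to a time shift.
\item[(P2)] A set of zero area meets $W^s_{loc}(z)$ in zero length for almost
every $z$.
\item[(P3)] If a $C^1$ curve meets $W^s_{loc}(z)$ transversally for all $z$ in a
set of positive area, then the intersection points form a set of positive length.
\end{itemize}

Call the level sets of $\Xi_+$ {\it stable leaves}, and those of $\Xi_-$
{\it unstable leaves}. By Theorem \ref{T2}, every stable leaf meets every
unstable leaf.

\begin{lemma}\label{leaf}
For almost every $z$ there are infinitely many $j\ge0$ such that $\Pi^j$ maps the
whole stable leaf of $z$ into $W^s_{loc}(\Pi^jz)$. This leaf is a $C^1$ curve
along which $d\xi\,da<0$. The analogous statements hold for unstable leaves, with
$d\xi\,da>0$.
\end{lemma}

\begin{proof}
Let $z$ be recurrent. If $\Xi_+$ were not constant on $W^s_{loc}(z)$, it would
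take a dyadic value there. Then some orbit asymptotic to that of $z$ would tend
to $\{\rho=0\}$, contradicting recurrence. Hence, in the coordinates of Theorem
\ref{T2}, $W^s_{loc}(z)$ contains a segment of the stable leaf of some measurable
radius $\varrho(z)>0$ around $z$. The baker's map halves lengths along stable
leaves, while $\limsup_j\varrho(\Pi^jz)>0$ almost everywhere. This proves the
first claim, and shows that the leaf is $C^1$.

If $d\xi\,da\ge0$ at some point of the leaf, then by Theorem \ref{T5} its image
would contain two points $z_1\ll z_2$. This is excluded by Proposition \ref{sep}.
For unstable leaves apply $\iota$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
The claim on the exponent is Lemma \ref{lyap}. The return map to
$\{b=0,\ y>0\}$ is $\Pi^2$, and almost every orbit meets this section. So it
suffices to show that $\Pi^2$ is ergodic.

Let $\varphi$ be a continuous function on $[-1,1]^2$, viewed as a function on
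$\Sigma$. Let $\varphi^+$ and $\varphi^-$ be the upper limits of its forward and
backward Birkhoff averages under $\Pi^2$. They agree almost everywhere. By
Theorem \ref{T2}, $\varphi^+$ is constant on each stable leaf where it is
defined, and $\varphi^-$ on each unstable leaf where it is defined.

Suppose that for some $c\in\R$ both $S=\{\varphi^+\le c\}$ and
$S'=\{\varphi^->c\}$ have positive area. The set $S\cap S'$ has zero area. Apply
the unstable version of (P2) to the union of its iterates, and use Lemma
\ref{leaf}. We find an unstable leaf $\Gamma\subset S'$, as in that lemma, such
that $\Gamma\cap S$ has zero length.

On the other hand, $\Gamma$ crosses the stable leaf of almost every point of $S$
transversally. There are an integer $j$ and a subset of $S$ of positive area on
which the inclusion of Lemma \ref{leaf} holds with this $j$, and on which the
first $j$ signs are constant. Apply (P3) to the image under $\Pi^j$ of the
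subarc of $\Gamma$ with these signs. Since $S$ is a union of stable leaves,
$\Gamma\cap S$ has positive length, a contradiction.

Hence $\varphi^+$ is constant almost everywhere. The functions $\varphi$ are
dense in $L^2(\Sigma)$, so $\Pi^2$ is ergodic.
\end{proof}

\section{More observations}

The proof gives no numerical value of $\mu_0$, because Propositions \ref{reg} and
\ref{sing} are asymptotic. In particular, we do not claim the theorems for the
mass ratios of silicon and germanium, which are about $5$ and $20$. Large $\mu$
is used only through Lemma \ref{avg}, Theorem \ref{T5} and Lemma \ref{ends}.
These are statements about a single arc, while Proposition \ref{upper} and the
Riccati equation (\ref{ric}) hold for all $\mu>1$. This may allow a verification
for specific mass ratios.

The weight $h^\ga$ in (\ref{var}) is used in both regimes. The gain in
(\ref{gain}) needs $\ga>0$, and the estimates of $G$ in Lemma \ref{avg} need
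$\ga<1/4$. Any value between these would serve.

Finally, the conjugacy of Theorem \ref{T2} is topological, and we do not claim
that it carries the area to Lebesgue measure. We have not studied the regularity
of the conjugacy, rates of mixing, or the transition from the stable orbits of
\cite{CH} to the regime treated here.

\end{document}
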